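\documentclass[10pt, reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\Area}{Area}

\numberwithin{equation}{section}

\begin{document}

\title{Isoperimetric constant of two-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every Riemannian two-sphere of nonconstant curvature carries a simple closed curve with $L^2<2\pi A$, where $L$ is its length and $A$ is the smaller of the two areas that it bounds. Hence the round sphere has the largest isoperimetric constant among all metrics on $S^2$, and it is the only maximizer. No curvature assumption is made. Equivalently, the round sphere has the best $L^1$ Sobolev inequality for functions of median zero.
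\end{abstract}

\maketitle

\section{Introduction}

Throughout this note $M$ is the two-sphere with a smooth Riemannian metric. Its isoperimetric constant is
$$I(M)=\inf_\Omega \frac{L(\partial\Omega)^2}{\min\{\Area(\Omega),\Area(M-\Omega)\}},$$
where $\Omega$ runs over proper subdomains with piecewise smooth boundary. This number is invariant under scaling. For a round sphere it equals $2\pi$, and hemispheres attain it. Lower bounds for $I(M)$ need geometric hypotheses and go back to Yau \cite{Ya} and Croke \cite{Cr}.

Hersch \cite{He} proved that the round sphere has the largest first eigenvalue among spheres of given area. The corresponding problem for the isoperimetric constant is the following.

\begin{question}
Does the round metric maximize $I(M)$?
\end{question}

For convex plane domains the analogous problem was solved by Esposito, Ferone, Kawohl, Nitsch and Trombetti \cite{EFKNT}, and the disk is the maximizer. For spheres, small disks give $I(M)\leq 4\pi$, and we know of no better bound in the literature. One has $I(M)\leq\frac12h^2\Area(M)$, where $h$ is the Cheeger constant, but the published bounds for $h$ are too weak to help. Papasoglu \cite{Pa} showed that $h^2\Area(M)\leq 256$, and the inequalities of Hersch and Cheeger give $h^2\Area(M)\leq32\pi$ (see \cite{BS}). Related nonsharp estimates are in \cite{Ba} and \cite{Ma}.

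We answer the question, including the case of equality.

\begin{theorem}
\label{Main}
Every Riemannian two-sphere satisfies
$$I(M)\leq 2\pi,$$
with equality only if $M$ is round. More precisely, if $M$ is not round then it contains a disk $\Omega$ with $\Area(\Omega)\leq\frac12\Area(M)$ and $L(\partial\Omega)^2<2\pi\Area(\Omega)$.
\end{theorem}

By the Federer--Fleming theorem (see \cite{Ch}) this can be restated in terms of functions.

\begin{corollary}
Suppose that
$$\Big(\int_M|\nabla v|\Big)^2\geq 2\pi\int_M v^2$$
for all Lipschitz functions $v$ with median zero. Then $M$ is round. Conversely, round spheres satisfy this inequality.
\end{corollary}

The proof begins with two classical devices: Hersch's conformal balancing, and the averaging over great circles in Pu's theorem \cite{Pu}. These do not suffice, because great circles need not bisect the area. Near the round metric the resulting loss is of first order, while the gain in length is of second order. We therefore cut each great circle into two halves and turn the halves about their common endpoints. The mean length of the resulting curves can still be computed exactly. The angles are chosen by a fixed point argument.

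One may also ask whether $h^2\Area(M)\leq4\pi$ for every two-sphere. This would imply the inequality of Theorem \ref{Main}. Our estimates do not prove it.

\section{The Proof}

Let $S$ be the unit sphere. We write $\E$ for the mean value, and all inner products and norms refer to probability measures. Unmarked norms are $L^2$ norms. For a function $v$ on $S$, let $v_l$ be its component in the spherical harmonics of degree $l$, and let $v_o$ and $v_e$ be its odd and even parts. Put $v_\perp=v-v_0-v_1$ and $\lambda_l=l(l+1)$. We use standard facts about spherical harmonics, for which see \cite{Gr}.

Scale $M$ to have area $4\pi$. By uniformization and Hersch's lemma \cite{He}, we may take $M$ to be $S$ with its metric multiplied by $\rho^2$, where $\rho>0$ and
$$\E\rho^2=1,\qquad (\rho^2)_1=0.$$
Put $f=\rho-1$ and $\mu=\E\rho$, so that $\|f\|^2=2(1-\mu)$. For a domain $\Omega$ set
$$\ell(\Omega)=\frac{L(\partial\Omega)}{2\pi},\qquad \tau(\Omega)=\frac{\Area(\Omega)}{2\pi}-1,$$
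with length and area measured in $M$. From now on we assume that
\begin{equation}
\label{hyp}
\ell(\Omega)^2\geq1-|\tau(\Omega)|\quad\text{for every disk $\Omega$ with piecewise smooth boundary.}
\end{equation}
We must show that $f=0$.

A \emph{frame} is a positive orthonormal basis $(p,m,u)$ of $\mathbb R^3$, and frames carry the Haar probability measure. A frame determines the meridian $s\mapsto p\cos s+m\sin s$, $0\leq s\leq\pi$. Define
$$Hv(u)=\E_x\,\sgn(u\cdot x)v(x),\qquad Bv(p,m,u)=\frac12\int_0^\pi v(p\cos s+m\sin s)\sin s\,ds.$$
The operator $H$ annihilates even functions. In odd degree $l$ it is multiplication by $h_l$, where $h_1=\frac12$ and $h_{l+2}=-\frac l{l+3}h_l$. Thus $h_3=-\frac18$, $h_5=\frac1{16}$ and $h_7=-\frac5{128}$. The operator $H_\perp v=H(v_\perp)$ has kernel $k(u\cdot x)$, where
\begin{equation}
\label{kernel}
k(z)=\sgn z-\tfrac32z,\qquad \E_x|k(u\cdot x)|=\tfrac5{12}.
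\end{equation}

\begin{lemma}
\label{harm}
(a) If $v$ is even and $\E v=0$, then $\|Bv\|^2\leq\frac13\|v\|^2$.

(b) For every $v$ we have $\E v_3^4\leq2.6\,\|v_3\|^4$ and $\E v_5^4\leq3.57\,\|v_5\|^4$.
\end{lemma}

{\bf Proof:} (a) Let $s,s'$ be independent with density $\frac12\sin s$, and let $P_l$ be the Legendre polynomials. By the Funk--Hecke formula,
$$\|Bv\|^2=\sum_l\|v_l\|^2\,\E P_l(\cos(s-s')).$$
For even $l\geq2$, $P_l(\cos d)$ is a convex combination of the functions $\cos jd$ with $j$ even, and the weight of $j=0$ is $P_l(0)^2\leq\frac14$. For even $j\geq2$ we have $\E\cos j(s-s')=(j^2-1)^{-2}\leq\frac19$. Each coefficient is therefore at most $\frac14+\frac34\cdot\frac19=\frac13$.

(b) The tensor square of the space of harmonics of degree $l$ contains one irreducible summand of each degree $j=0,\dots,2l$. By Schur's lemma, multiplication of functions maps this summand into degree $j$ and multiplies squared norms by a constant $m_j$. Taking the trace and using the addition theorem gives $m_j=\frac12(2l+1)^2\int_{-1}^1P_l^2P_j$. This vanishes for odd $j$, and $m_0=2l+1$. The values for $j=2,4,\dots,2l$ are
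$$\tfrac{28}{15},\ \tfrac{14}{11},\ \tfrac{700}{429}\quad(l=3),\qquad
\tfrac{110}{39},\ \tfrac{22}{13},\ \tfrac{880}{663},\ \tfrac{5390}{4199},\ \tfrac{8316}{4199}\quad(l=5).$$
If $\|v_l\|=1$, the component of $v_l\otimes v_l$ of degree $0$ has squared norm $\frac1{2l+1}$. Hence $\E v_l^4\leq1+\frac{2l}{2l+1}m_2$ in both cases.
\qed

\medskip

Great circles give a first bound on $\rho$.

\begin{lemma}
\label{apriori}
We have $\|\rho-\mu\|\leq\frac5{13}$ and $\|f\|^2\leq\frac2{13}$.
\end{lemma}

{\bf Proof:} Put $\sigma_o=\|\rho_o\|$, $\sigma_e=\|\rho_e-\mu\|$ and $\sigma^2=\sigma_o^2+\sigma_e^2=1-\mu^2$. We average (\ref{hyp}) over the hemispheres $\{x:u\cdot x>0\}$. As a function of $u$, $\ell$ is the Funk transform of $\rho$, whose multipliers are $P_l(0)$. So $\E\ell^2\leq\mu^2+\frac14\sigma_e^2$. Also
$$\tau=H_\perp(\rho^2)=2\mu H_\perp\rho_o+2H_\perp\big((\rho_e-\mu)\rho_o\big),$$
and (\ref{kernel}) gives $\E|\tau|\leq\frac14\mu\sigma_o+\frac56\sigma_o\sigma_e$. It follows that
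$$\tfrac14\mu\sigma_o\ \geq\ \sigma_o^2-\tfrac56\sigma_o\sigma_e+\tfrac34\sigma_e^2\ \geq\ \tfrac9{40}\sigma^2+\tfrac25\sigma_o^2\ \geq\ \tfrac35\sigma\sigma_o.$$
The middle step holds because $(\frac56)^2<4\cdot\frac38\cdot\frac{21}{40}$. If $\sigma_o=0$ this chain forces $\sigma=0$. Hence $\sigma\leq\frac5{12}\mu$ in all cases, which means that $\sigma\leq\frac5{13}$ and $\mu\geq\frac{12}{13}$.
\qed

\bigskip

Next we describe the turning angles. Fix the constants
$$a=\tfrac8{15},\qquad T=0.14.$$
For an odd measurable function $\varepsilon$ on $S$ with $|\varepsilon|\leq a$, let $t=t[\varepsilon]$ be the odd solution of $-\Delta t=\frac32\varepsilon_\perp$. Let $\mathcal T$ be the set of all such $t$. It is convex. By elliptic regularity and weak-$*$ compactness, it is compact in $C^1(S)$.

To $t\in\mathcal T$ we attach the odd function $\psi=H_\perp\varepsilon=\frac23H(-\Delta t)$. For odd $l\geq3$ put
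$$y_l=\|\psi_l\|^2,\qquad g_l=\frac3{2\lambda_lh_l^2},\qquad G_l=g_ly_l,$$
and let $y=\sum y_l$ and $G=\sum G_l$. The numbers $g_l$ increase, with $g_3=8$, $g_5=12.8$ and $g_7>17.5$. Directly from the definitions,
\begin{equation}
\label{modes}
t_l=h_lg_l\psi_l,\qquad \|t_l\|^2=\frac{3G_l}{2\lambda_l},\qquad \langle\varepsilon,t\rangle=G.
\end{equation}

\begin{lemma}
\label{size}
Every $t\in\mathcal T$ satisfies $|t|\leq T$ and $\frac\pi2|\nabla t|\leq\frac34$.
\end{lemma}

{\bf Proof:} The Green's function for odd functions is $\artanh(u\cdot x)$. Thus $t(u)=\frac32\E_x\Gamma(u\cdot x)\varepsilon(x)$ with $\Gamma(z)=\artanh z-\frac32z$. On $(0,1)$ the function $\Gamma$ changes sign once, at $z_0=0.8585\ldots$. Its primitive $z\artanh z+\frac12\log(1-z^2)-\frac34z^2$ equals $-0.1151\ldots$ at $z_0$ and $\log2-\frac34$ at $1$. So $\int_0^1|\Gamma|<0.175$, and $|t|\leq\frac45\cdot0.175=T$.

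Differentiating under the integral and using the Cauchy--Schwarz inequality, we get
$$|\nabla t|\leq\frac45\cdot\frac2\pi\int_0^{\pi/2}\big|1-\tfrac32\sin^2s\big|\,ds\leq\frac45\sqrt{\frac{11}{32}}<\frac3{2\pi}.$$
\qed

\medskip

Fix $t\in\mathcal T$. The frames with a given pole $p$ form a circle. We parametrize it by the longitude $\theta$, so that $m'=u$ and $u'=-m$, and we usually omit $p$ from the notation. Put
$$\xi(\theta)=-\tfrac\pi2\,t(u(\theta)),\qquad \nu(\theta)=\theta+\xi(\theta),\qquad \bar\nu(\theta)=\theta-\xi(\theta).$$
Then $\xi'=\frac\pi2\nabla t(u)\cdot m$, so $\nu$ and $\bar\nu$ are increasing $C^1$ diffeomorphisms of the circle. The function $\xi$ is \emph{antiperiodic}, meaning that $\xi(\theta+\pi)=-\xi(\theta)$. Hence $\nu(\theta+\pi)=\bar\nu(\theta)+\pi$.

Let $\Lambda(p,\alpha)$ be the lune with vertices $\pm p$ between the longitudes $\theta_1=\nu^{-1}(\alpha)$ and $\theta_2=\nu^{-1}(\alpha+\pi)$. Mean values over lunes are taken with $p$ and $\alpha$ uniformly distributed. Each $\theta_i$ then has density $1+\xi'$ with respect to the uniform measure.

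\begin{lemma}
\label{lunes}
For every $t\in\mathcal T$,
$$\tfrac12\|f\|^2\leq\tfrac32\langle\psi,f\rangle+a\,\E|\tau(\Lambda)|+\tfrac1{30}\|f-4\psi\|^2+\sum_l r_l,$$
where $r_3=0$, $r_5=0.064\,y_5$, and $r_l=0.02\,G_l$ for odd $l\geq7$.
\end{lemma}

{\bf Proof:} We first compute the mean length. It is
$$\E\ell(\Lambda)=\E\big[(1+\tfrac\pi2\nabla t(u)\cdot m)\,\rho(x)\big],\qquad x=p\cos s+m\sin s,$$
where the frame is random and $s$ is uniform in $[0,\pi]$. With $x'=-p\sin s+m\cos s$, the frame $(x,x',u)$ is uniformly distributed and independent of $s$. Since $m=x\sin s+x'\cos s$, averaging over $s$ replaces $\frac\pi2m$ by $x$. By the divergence theorem on the hemisphere centered at $x$, the mean of $\nabla t(u)\cdot x$ over $u\perp x$ is $H(-\Delta t)(x)$. Therefore
\begin{equation}
\label{length}
\E\ell(\Lambda)=\langle1+\tfrac32\psi,\rho\rangle=1-\tfrac12\|f\|^2+\tfrac32\langle\psi,f\rangle.
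\end{equation}

Now consider a single lune. Let $Z$ be $1$ on $\Lambda$ and $-1$ elsewhere. Its mean is $\tau_0=(\theta_2-\theta_1-\pi)/\pi$, and $|\tau_0|\leq T$. If $c\in S$ is the center of the lune, then
$$Z_\perp(x)=Z(x)-\tau_0-\tfrac32\cos(\tfrac\pi2\tau_0)\,c\cdot x.$$
Suppose $\tau_0\geq0$; the other case follows by passing to the complement. Then $c\cdot x\geq-\frac\pi2\tau_0$ on $\Lambda$ and $c\cdot x\leq0$ off $\Lambda$. So $|Z_\perp|\leq1+(\frac{3\pi}4-1)T<\frac65$. Also
$$\|Z_\perp\|^2=\tfrac14-\tau_0^2+\tfrac34\sin^2(\tfrac\pi2\tau_0)<0.27.$$
Our normalization gives $\rho^2=1+2f_\perp+(f^2)_\perp$. Hence $\tau=\tau_1+\tau_2$, where
$$\tau_1=\langle Z,1+2f_\perp\rangle,\qquad \tau_2=\langle Z_\perp,f^2\rangle.$$
By Lemma \ref{apriori}, $|\tau_1|\leq0.54$ and $|\tau_2|\leq\frac3{16}$. In particular $|\tau|\leq\frac34$. In this range
\begin{equation}
\label{root}
1-\sqrt{1-|\tau|}-a|\tau|\leq\tfrac38\big(|\tau|-\tfrac3{16}\big)_+^2.
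\end{equation}
Indeed, write $\sqrt{1-|\tau|}=\frac78-v$ with $-\frac18\leq v\leq\frac38$. The left side is $\frac8{15}v(v+\frac18)$, which is nonpositive for $v\leq0$. For $v\geq0$ we have $|\tau|-\frac3{16}\geq\frac3{64}+\frac{11}8v$, and the quadratic $\frac38(\frac3{64}+\frac{11}8v)^2-\frac8{15}v(v+\frac18)$ is positive, having negative discriminant. From (\ref{hyp}) and (\ref{root}) we conclude that
\begin{equation}
\label{each}
1\leq\ell+a|\tau|+\tfrac38\tau_1^2\quad\text{for every lune }\Lambda(p,\alpha).
\end{equation}

It remains to bound $\E\tau_1^2$. Since $\int_{\theta_1}^{\theta_2}(1+\xi')=\pi$,
$$\tau_1=\frac1\pi\int_{\theta_1}^{\theta_2}\big(2B(f_\perp)_o-\xi'\big)\,d\theta+\frac1\pi\int_{\theta_1}^{\theta_2}q\,d\theta,\qquad q=2B(f_\perp)_e.$$
Let $R=2H_\perp f-t$, evaluated at $u(\theta)$. The first integrand is $-\frac\pi2R'$, so the first term is $\frac12(R(\theta_1)-R(\theta_2))$. As $R^2$ has period $\pi$ and $\xi'$ is antiperiodic, $\E R(\theta_i)^2=\|R\|^2$. So the first term has norm at most $\|R\|$.

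The function $q$ has period $\pi$ and mean zero on each circle of frames. The second term is thus an integral over the interval between $\theta_1+\pi$ and $\theta_2$, which has length at most $\pi T$. A given $\theta$ lies in this interval exactly when $\alpha+\pi$ lies between $\bar\nu(\theta)$ and $\nu(\theta)$. This has probability at most $T/2$. By the Cauchy--Schwarz inequality and Lemma \ref{harm}(a), the second term has squared norm at most $T^2\|q\|^2\leq\frac43T^2\|f_e\|^2$. Consequently
$$\tfrac38\E\tau_1^2\leq\tfrac38\big(\tfrac1{16}+\tfrac43T^2\big)\big(16\|R\|^2+\|f_e\|^2\big)\leq\tfrac1{30}\big(16\|R\|^2+\|f_e\|^2\big).$$

By (\ref{modes}), $R_l=2h_l(f_l-4\psi_l)-h_l(g_l-8)\psi_l$. For $l=3$ this gives $16\|R_3\|^2=\|f_3-4\psi_3\|^2$. For $l\geq5$ we use $|h_l|\leq\frac1{16}$ and $\|v+w\|^2\leq4\|v\|^2+\frac43\|w\|^2$ to get
$$\tfrac{16}{30}\|R_l\|^2\leq\tfrac1{30}\|f_l-4\psi_l\|^2+\tfrac{32}{45}h_l^2(g_l-8)^2y_l.$$
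The last term equals $r_5$ when $l=5$. When $l\geq7$ it is at most $\frac{32}{45}\|t_l\|^2\leq r_l$. Now average (\ref{each}) and use (\ref{length}).
\qed

\bigskip

The next lemma chooses $t$. The gain from turning the half circles appears as the negative mean of $\chi$.

\begin{lemma}
\label{fixed}
There are $t\in\mathcal T$ and an even function $\chi$ on $S$ such that

(a) $a\,\E|\tau(\Lambda)|=\langle\psi+\chi,\rho^2\rangle$;

(b) $\E\chi=-G$ and $\|\chi+G\|^2\leq\frac{32}{225}\sum_lG_l/\lambda_l-\frac13G^2$;

(c) $|\chi|\leq0.075$ and $|\psi|+\frac23|\chi|\leq\frac29$ everywhere.
\end{lemma}

{\bf Proof:} Given $t\in\mathcal T$, call a measurable function $e=e(p,\alpha)$ on frames \emph{admissible} if it is antiperiodic, $|e|\leq a$, and
$$e(p,\alpha)\,\tau(\Lambda(p,\alpha))=a\,|\tau(\Lambda(p,\alpha))|.$$
Admissible functions form a convex set containing $a\sgn\tau$. For such an $e$ put
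$$\hat e=\tfrac12\big(\nu'\cdot e\circ\nu+\bar\nu'\cdot e\circ\bar\nu\big),$$
and let $\varepsilon(u)$ be the mean of $\hat e$ over the frames with third vector $u$. The function $\hat e$ is antiperiodic, and $|\hat e|\leq a$ because $\nu'+\bar\nu'=2$. So $\varepsilon$ is odd and $|\varepsilon|\leq a$.

Assign to $t$ the set of all the resulting functions $t[\varepsilon]$. This is a nonempty convex subset of $\mathcal T$, and the assignment has closed graph. To see the latter, let $t_n\to t$ in $C^1$, and let $e_n$ be admissible for $t_n$. The corresponding functions $\tau$, $\nu^{-1}$ and $\bar\nu^{-1}$ converge uniformly. Hence a weak-$*$ limit $e$ of a subsequence of $e_n$ is admissible for $t$, and along this subsequence $\varepsilon_n\to\varepsilon$ weakly.

The Kakutani--Fan theorem \cite{Fa} says that a set-valued self-map of a nonempty compact convex subset of a locally convex space has a fixed point if it has closed graph and nonempty convex values. We can therefore fix $t$ and an admissible $e$ with $t=t[\varepsilon]$.

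(a) On each circle of frames let
$$\eta(\theta)=\frac1{2\pi}\int_0^{2\pi}e(\alpha)\sgn\sin(\theta-\alpha)\,d\alpha.$$
This is the antiperiodic primitive of $\frac2\pi e$. Write $\eta\circ\nu=\zeta_++\zeta_-$, where $\zeta_\pm=\frac12(\eta\circ\nu\pm\eta\circ\bar\nu)$. Let $\theta_p(x)$ be the longitude of $x$ about $p$. The adjoint of $B$ is given by $B^*\zeta(x)=\E_p\,\zeta(p,\theta_p(x))$. The point $x$ lies in $\Lambda(p,\alpha)$ exactly when $\sin(\nu(\theta_p(x))-\alpha)>0$, so
$$a\,\E|\tau|=\E(e\tau)=\langle B^*\zeta_++B^*\zeta_-,\rho^2\rangle.$$
The function $\zeta_+$ is the antiperiodic primitive of $\frac2\pi\hat e$. It is therefore given by the formula for $\eta$ with $\hat e$ in place of $e$. Since $\sgn\sin(\theta_p(x)-\theta)=\sgn(u(\theta)\cdot x)$, we get $B^*\zeta_+=H\varepsilon$. This differs from $\psi$ by a harmonic of degree one, which is orthogonal to $\rho^2$. The function
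$$\zeta_-(\theta)=\frac1\pi\int_{\theta-\xi(\theta)}^{\theta+\xi(\theta)}e$$
has period $\pi$, so $\chi=B^*\zeta_-$ is even. This proves (a).

(b) The mean of $(\eta\circ\nu)\nu'=(\zeta_++\zeta_-)(1+\xi')$ is zero on each circle. Dropping the antiperiodic terms and integrating by parts gives
$$\E\chi=\E\zeta_-=-\E(\zeta_+\xi')=\tfrac2\pi\E(\hat e\,\xi)=-\langle\varepsilon,t\rangle=-G.$$
We have $|\zeta_-|\leq a|t(u)|$. The function $\chi+G=B^*(\zeta_-+G)$ is even with mean zero. By Lemma \ref{harm}(a) and duality,
$$\|\chi+G\|^2\leq\tfrac13\|\zeta_-+G\|^2\leq\tfrac13(a^2\|t\|^2-G^2).$$
Now (b) follows from (\ref{modes}).

(c) First, $|\chi|\leq aT<0.075$. Fix $x$ and abbreviate $k=k(u\cdot x)$. By (\ref{kernel}),
\begin{equation}
\label{deficit}
\tfrac29-\psi(x)=\E\big(a|k|-\hat ek\big),
\end{equation}
where the mean is over frames. The integrand is nonnegative and has period $\pi$.

Fix $p\neq\pm x$. Let $\theta_0=\theta_p(x)$, and let $J$ be the interval with endpoints $\nu(\theta_0)$ and $\bar\nu(\theta_0)$. For $\alpha\in J$ put $v=\frac32(\alpha-\theta_0)$. Since $\frac32|\xi|\leq\frac{3\pi}4T<\frac13$, we have $|v|\leq\frac13$. Also $\int_Jv=0$. Name the maps $\nu,\bar\nu$ as $\nu_1,\nu_2$, so that $\nu_1(\theta_0)$ is the left endpoint of $J$.

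The interval $\nu_1^{-1}(J)$ lies to the right of $\theta_0$. On it, with $\alpha=\nu_1(\theta)$,
$$-k\geq1-\tfrac32(\theta-\theta_0)\geq\tfrac23-v,\qquad a+\hat e\geq\tfrac12(a+e(\alpha))\,\nu_1'.$$
The interval $\nu_2^{-1}(J)$ lies to the left of $\theta_0$. On it, with $\alpha=\nu_2(\theta)$,
$$k\geq\tfrac23+v,\qquad a-\hat e\geq\tfrac12(a-e(\alpha))\,\nu_2'.$$
The two intervals have total length at most $2\pi T<\pi$. So the integral of $a|k|-\hat ek$ over a period is at least
$$\int_J\big(\tfrac23a-ve\big)=\pm\frac23\int_Je+\int_J(a\mp e)\big(\tfrac23\pm v\big).$$
The last integral is nonnegative for either sign. Thus the mean of $a|k|-\hat ek$ over this circle of frames is at least $\frac23|\zeta_-(\theta_0)|$. Averaging over $p$ in (\ref{deficit}) gives $\psi(x)+\frac23|\chi(x)|\leq\frac29$. Applying this also at $-x$ proves (c).
\qed

\bigskip

The last ingredient is an inequality between real numbers. Put $F=\frac{97}{30}$.

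\begin{lemma}
\label{real}
Let $\psi,\chi,\varphi,G$ be real numbers with $|\chi|\leq0.075$, $|\psi|+\frac23|\chi|\leq\frac29$ and $G\geq0$. Put
$$A=\tfrac7{15}-\chi,\qquad W=\frac{(FA+2\chi)^2}{4A(A^2-\psi^2)}.$$
Then
$$\psi^2W\leq(5.6006-20.8\,G)\psi^2+13.4(\chi+G)^2+10(\psi-\varphi)^2+266\,\varphi^4.$$
\end{lemma}

{\bf Proof:} We first show that
\begin{equation}
\label{W}
W\leq5.6006+33.3\,\psi^2+20.8\,\chi+29.4\,\chi_+.
\end{equation}
Let $V(\chi)=(FA+2\chi)^2/4A^3$ be the value of $W$ at $\psi=0$. It is increasing and logarithmically convex, with $V(-0.075)<4.035$, $V(0)<5.6006$ and $V(0.075)<8.35$.

For $\chi\leq0$, convexity gives $V\leq5.6006+20.8\chi$. Moreover $W=V+V\psi^2/(A^2-\psi^2)$, and
$$\frac V{A^2-\psi^2}\leq\frac{5.6006}{(7/15)^2-(2/9)^2}<33.3.$$
This proves (\ref{W}) for $\chi\leq0$.

Let $\chi\geq0$. As $W$ is convex in $\psi^2$, it is enough to treat $\psi=0$ and $\psi=\frac29-\frac23\chi$. The first case follows from the convexity of $V$. In the second,
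$$W=\frac{(\frac{679}{450}-\frac{37}{30}\chi)^2}{4(\frac7{15}-\chi)(\frac{11}{45}-\frac13\chi)(\frac{31}{45}-\frac53\chi)}.$$
This function is logarithmically convex, with $W>7$ and $(\log W)'>4$ at $\chi=0$. So $W''>112$, and $W-33.3\psi^2$ is convex in $\chi$. It remains to check the endpoints. At $\chi=0$ the two sides of (\ref{W}) are $7.243$ and $7.245$, to three decimals. At $\chi=0.075$ they are $10.348$ and $10.353$. This proves (\ref{W}).

Put $\delta=\chi+G$. In view of (\ref{W}), we must show that
$$N=\psi^2\big(33.3\,\psi^2+20.8\,\delta+29.4\,\chi_+\big)-13.4\,\delta^2$$
is at most $10(\psi-\varphi)^2+266\varphi^4$. Using $\chi_+\leq|\delta|$ and maximizing over $\delta$ gives $N\leq80.4\,\psi^4$. Using instead $29.4\chi_+\leq14.2|\delta|+22.8(\frac29-|\psi|)$ gives
$$N\leq\psi^2\big(56.16\,\psi^2+22.8(\tfrac29-|\psi|)\big).$$
The bracket is convex in $|\psi|$ and is less than $2.78$ at $|\psi|=0.185$ and at $|\psi|=\frac29$. For $|\psi|\leq0.185$ we have $80.4\psi^2<2.78$. Hence
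$$N\leq\min\{80.4\,\psi^4,\ 2.78\,\psi^2\}.$$
The tangent line bound $r^4\geq0.864\,r-0.3888$ shows that $3.59(1-r)^2+3.3\,r^4\geq1$ for all real $r$. We may assume $\psi\neq0$ and take $r=\varphi/\psi$. Then
$$N\leq2.78\cdot3.59\,(\psi-\varphi)^2+80.4\cdot3.3\,\varphi^4\leq10(\psi-\varphi)^2+266\,\varphi^4.$$
\qed

\bigskip

{\bf Proof of Theorem \ref{Main}:} Take $t$ and $\chi$ from Lemma \ref{fixed}, so that
$$a\,\E|\tau|=-G+\langle\psi+\chi,2f+f^2\rangle.$$
Insert this in Lemma \ref{lunes}. With $A=\frac7{15}-\chi$, the result is
\begin{equation}
\label{key}
G-\sum_lr_l\leq\E\big[-(A-\psi)f^2+(F\psi+2\chi)f\big]+\tfrac8{15}y.
\end{equation}
By Lemma \ref{fixed}(c) we have $A>|\psi|$. So the expression in brackets is at most $\frac{(F\psi+2\chi)^2}{4(A-\psi)}$. Since $\psi$ is odd and $\chi$ is even, the mean of this quantity over the two points $\pm x$ is $\chi^2/A+\psi^2W$.

Put $\delta=\chi+G$, which has mean zero, and let $A_0=\frac7{15}$. Expanding $\chi^2/A=A_0^2/A-A_0-\chi$ about $\chi=-G$ gives
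$$\E\frac{\chi^2}A=\frac{G^2}{A_0+G}+\E\frac{A_0^2\,\delta^2}{(A_0+G)^2A}\leq\tfrac{15}7G^2+2.6\,\|\delta\|^2.$$
We bound $\psi^2W$ by Lemma \ref{real}, applied at each point with
$$\varphi=0.815\,\psi_3+0.25\,\psi_5.$$
Since $5.6006+\frac8{15}<6.134$, inequality (\ref{key}) yields
$$G-\sum_lr_l\leq(6.134-20.8\,G)\,y+\tfrac{15}7G^2+16\|\delta\|^2+10\|\psi-\varphi\|^2+266\,\E\varphi^4.$$
Now apply Lemma \ref{fixed}(b) and note that $\frac{16}3-\frac{15}7>3.19$. Collecting terms by degree, we obtain
\begin{equation}
\label{last}
\sum_lc_ly_l+G\,(3.19\,G+20.8\,y)\leq266\,\E\varphi^4,
\end{equation}
where
\begin{align*}
c_3&=8\big(1-\tfrac{512}{225\cdot12}\big)-6.134-10(0.185)^2>0.006,\\
c_5&=12.8\big(1-\tfrac{512}{225\cdot30}\big)-0.064-6.134-10(0.75)^2>0.006,\\
c_l&\geq17.5\big(1-\tfrac{512}{225\cdot56}-0.02\big)-6.134-10>0.3\qquad(l\geq7).
\end{align*}

By Lemma \ref{harm}(b), $\|\varphi\|_{L^4}\leq\sqrt{1.072\,y_3}+\sqrt{0.119\,y_5}$. We also have
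$$G\geq8y_3+12.8\,y_5,\qquad 3.19\,G+20.8\,y\geq46.3\,y_3+61.6\,y_5.$$
Two applications of the Cauchy--Schwarz inequality give
$$\|\varphi\|_{L^4}^2\leq0.1433\,G,\qquad \|\varphi\|_{L^4}^2\leq0.0251\,(3.19\,G+20.8\,y).$$
Since $266\cdot0.1433\cdot0.0251<0.96$, inequality (\ref{last}) implies $\sum c_ly_l\leq0$.

Therefore $\psi=0$ and $G=0$, and $\chi=0$ by Lemma \ref{fixed}(b). Now (\ref{key}) reads $0\leq-\frac7{15}\|f\|^2$, so $\rho=1$ and $M$ is round.

It follows that on a sphere which is not round some disk violates (\ref{hyp}). That disk or its complement is the one required by the theorem.
\qed

\end{document}
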